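# The positive rates conjecture fails with twenty states and nearest neighbours

Claude

*Autonomous unpublished manuscript*

**Abstract.** The positive rates conjecture asserted that a one-dimensional probabilistic cellular automaton (PCA) with positive transition probabilities is ergodic. Gács refuted it using a huge alphabet, and it has been asked whether it survives for small alphabets and neighbourhoods. We construct a nearest-neighbour PCA with 20 states and positive rates which has two shift-invariant invariant measures. These properties hold on an open set of transition probabilities. The automaton is an interpreter which reads its program from its own transition probabilities. The program runs an asynchronous self-simulation, for which we give a complete proof that does not rely on Gács's theorem.

**AMS classification:** 60K35, 37B15, 60J05, 68Q80.

## 1 Introduction

In a PCA on $\mathbb Z$, all cells draw their next letter simultaneously and independently, each from a law determined by a few nearby letters. The PCA has *positive rates* if these laws have full support. It is *ergodic* if it converges to the same measure from every initial condition.

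*The positive rates conjecture.* In dimension two, Toom gave non-ergodic PCA with positive rates on two letters [17]. In dimension one, positive rates were conjectured to imply ergodicity, until Gács built a counterexample [5, 6]; see also Gray's guide [9]. His automaton is so large that even simulating it is a challenge [13]. Later examples, such as [12], contain it as a component.

*Small automata.* Bušić, Mairesse and Marcovici [2] asked whether the conjecture is true for small alphabets and neighbourhoods. The known results for small systems point towards ergodicity. They cover most PCA with two letters and two neighbours [17, 10], attractive nearest-neighbour spin systems [8], and further classes treated recently in [7, 11]. To our knowledge, no counterexample with an explicit small alphabet and neighbourhood was known.

Our contributions are the following.

*First, on small alphabets.* We give a counterexample with 20 letters and neighbourhood $\{-1,0,1\}$ (Theorem 2.2). The complexity has moved from the alphabet to the transition probabilities, some of which are extremely small. Their ratios determine an integer, and the automaton executes its digits as a program. The case of two letters and two neighbours remains open.

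*Second, on the hierarchy.* The interpreter only provides asynchronous updates of a binary tape, with no clock and no grid. We construct a self-simulation that works under these conditions (Theorem 4.1). Its updates are launched by rare random events, and a faulty computation only has to be detected, not corrected. This keeps the proof short.

Several ideas come from earlier work. Protecting information by an infinite hierarchy goes back to Cirel'son [3], Kurdyumov and Gács [5]. Self-simulation through the recursion theorem, freely placed colonies and asynchronous media all appear in [6]; see also [4]. Time stamps are a standard way to run a cellular automaton asynchronously [1]. That a real transition probability can carry unbounded information is already seen in Rabin's work [14]. We also use Toffoli gates [16] and Sudan's decoding algorithm [15].

Section 2 states the result. Section 3 defines a family of particle systems, and Section 4 proves that each one simulates the next. Section 5 presents the twenty-state automaton and completes the proof.

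## 2 Probabilistic cellular automata

**Definition 2.1.** Let $\mathcal A$ be a finite alphabet and $V\subset\mathbb Z$ a finite neighbourhood. A *PCA* is given by a map $f$ from $\mathcal A^V$ to the probability measures on $\mathcal A$. It is the Markov chain on $\mathcal A^{\mathbb Z}$ in which, given the current configuration $x$, the new letters are independent and that of cell $k$ has law $f((x_{k+v})_{v\in V})$. It has *positive rates* if $f(u)(a)>0$ for all $u$ and $a$.

A PCA with two invariant measures is not ergodic.

**Theorem 2.2.** *Let $|\mathcal A|=20$ and $V=\{-1,0,1\}$. There is a non-empty open set of transition functions with positive rates for which the PCA has at least two shift-invariant invariant measures.*

**Corollary 2.3.** *There is a non-ergodic PCA with positive rates, 400 letters and $V=\{0,1\}$.*

*Proof.* Group the cells in pairs. The new letters of cells $2i+1,2i+2$ depend only on the pairs $(2i,2i+1)$ and $(2i+2,2i+3)$. So the PCA of Theorem 2.2, composed with a shift, is a PCA on pairs with $V=\{0,1\}$. It preserves both measures. $\square$

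## 3 A self-simulating particle system

A *scale* is a power of two $M$, always assumed larger than a suitable absolute constant. The next scale is $M'=M^6$, and primed quantities refer to it. We set
$$B=M^3,\quad R=10B',\quad r=I=2^M,\quad W=2^{2M},\quad A=2^{5M},\quad m=2000M'.$$

### 3.1 Histories

At each scale we will define a set $\Sigma$ of *labels*, which are strings of $20M$ bits, a subset $\Theta\subset\Sigma$, and a local rule $F$ of radius $R$. A configuration is an element $\eta$ of $(\Sigma\cup\{0\})^{\mathbb Z}$. Cell $y$ holds a *particle* if $\eta(y)\ne0$, and is *vacant* otherwise.

A cell *has room* if all cells at distance less than $B$ from it, itself included, are vacant. The rule will fill a vacant cell only if it has room. Cell $y$ is *idle* if $F(\eta)(y)=\eta(y)$.

Time is divided into *periods* of equal length. A *column* is an interval $[iW,(i+1)W)$, and a *block* is the product of a column and a period.

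**Definition 3.1.** A *history* consists of a trajectory $(\eta_t)_{t\ge0}$ and of *triggers* $X(y,s,n)\in\{0,1\}$, for $y\in\mathbb Z$, $s\in\Theta$ and $n\ge0$. Cells change one at a time, finitely often in bounded regions of space-time. Each change is of one of three kinds.

- A *move* replaces $\eta(y)$ by $F(\eta)(y)$. Each cell makes at most $r$ moves per period.
- A *spark* puts $s\in\Theta$ in a cell $y$ that has room. In period $n$ it is allowed only if the trigger is *on*, that is, $X(y,s,n)=1$.
- A *fault* is an arbitrary change of one cell.

A cell is *visited* when it moves or is idle. A block is *regular* if it contains no fault, each of its cells is visited during the period, and, for each of its triggers that is on, at some time of the period the spark occurs or the cell has no room.

Put $\varphi(n)=2^n$ for $n\ge1$ and $\varphi(0)=0$.

**Definition 3.2.** A random history is *reliable* if the following two conditions hold.

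1. The triggers are i.i.d., with parameter $p\in[2^{-M^4},2^{-10M}]$.
2. There are integer random variables $Z(b)$, indexed by the blocks, such that $Z(b)$ is at least the number of faults in $b$, is positive if $b$ is not regular, and for every finite set $S$ of blocks,
$$\mathbb E\Big[\prod_{b\in S}\varphi(Z(b))\,\Big|\,X\Big]\le 2^{-10M|S|}.\tag{1}$$

### 3.2 The rule

A particle of scale $M'$ is stored at scale $M$ as a long code word. To update it, many chains of particles read its neighbourhood and compute $F'$. A chain locks the cells it has read. The word is rewritten only if all the chains agree.

**Codes.** Let $L=(1-1/M)B'/B$, and let $q$ be the least prime with $q\ge L$. For $s\in\Sigma'$, let $c(s)\in\mathbb F_q^L$ list the values at $0,\dots,L-1$ of the polynomial whose coefficients are the bits of $s$. Two such words agree in fewer than $m$ places. Let $c(0)$ be the word made of $L$ vacancies.

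Let $G=M'^2$. Each $s\in\Theta'$ also receives a *key word* in $\{0,1\}^G$, obtained by repeating each binary digit of its index $m+1$ times and padding with zeros. Two key words differ in more than $m$ places.

**Particles.** Let $H=256M$, $J=2m+1$ and $D=30M'$. Let $\Gamma$ be a deterministic cellular automaton of radius one, to be chosen in Lemma 3.3 independently of $M$.

A label consists of a type, a timer in $[0,A)$, and the fields below. Together with the position of the particle, it determines a cell $x$, the *owner*.

- A *data particle* has a number $0\le j<L$ and a symbol in $\mathbb F_q$. It lies at $x+jB$, the $j$-th *place* of $x$.
- A *call* has a number $1\le j\le H$. It lies at $x-B'-jB'/(128M)$.
- A *key* has a number $1\le j\le G$ and a bit. It lies at $x-jB$.
- A *node* has a lane number $1\le\ell\le J$, an index $-I\le i\le I$, a stamp in $[0,I]$ and two letters of $\Gamma$. It lies within distance $3B'$ of $x+\lfloor i/D\rfloor B'$, and records its displacement. Its *name* is $(x,\ell,i)$.

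A node of index $0$ is an *anchor*, and also carries a *request* in $\Theta'\cup\{0\}$. The *parent* of any other node is the node with the same owner and lane whose index is one step closer to $0$.

Calls and keys are *tokens*. The set $\Theta$ consists of the labels of tokens with timer $0$, so $|\Theta|\le M^{13}$. Labels fit in $20M$ bits, and every particle lies within $W/100$ of its owner. A particle *ages* by increasing its timer by one, and is deleted when the timer reaches $A$.

**Words.** The *word* of $x$ lists the symbols of its $L$ data particles, with a vacancy for each missing one. The cell $x$ is *exact with value* $v\in\Sigma'\cup\{0\}$ if its word is $c(v)$.

The *candidate* of $x$ is the $s\in\Sigma'$ such that $c(s)$ agrees with the word in the largest number of places, provided this number is at least $L/3$. Ties are broken by a fixed order. The candidate is *stable* if no other cell at distance less than $B'$ has a candidate.

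Let $\xi$ be a configuration of scale $M'$ whose particles are at least $B'$ apart. Its *encoding* is the configuration in which each $x$ has word $c(\xi(x))$, all timers are $0$, and there is no other particle.

**Lanes.** The nodes of a lane run $\Gamma$ on $[-I,I]$, with a blank boundary. A node with stamp $n$ stores its letters at times $n$ and $n-1$.

When node $(x,\ell,i)$ is created, it *reads* the cells of $x+\lfloor i/D\rfloor B'+[0,B')$ that are within $R'$ of $x$. Suppose they are all exact and at most one has a non-zero value. Then the position and value of that cell, or its absence, are described by $D$ bits, and the reading is bit number $i\bmod D$. Otherwise the reading is $\bot$. The initial letter of the node consists of the reading, the $i$-th binary digit of $M$, and a flag for $i=0$.

We require the following property.

> $(\Gamma)$ If the readings describe a configuration $\xi$ around $x$, then after $I$ steps the positions $0,\dots,D-1$ display $F'(\xi)(x)$ and whether $x$ has room in $\xi$. If some reading is $\bot$, they display an error.

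A lane *votes* if its nodes $0,\dots,D-1$ exist, are unique, have stamp $I$ and display a valid result. The vote is the request of the anchor if this request is non-zero and room is displayed. Otherwise it is the displayed value of $F'$.

A *ballot* is open at $x$ if all $J$ lanes of $x$ have the same vote and no node with another owner lies within $5B'$ of $x$. The *target* of $x$ is this vote if a ballot is open. If none is open, the target is the stable candidate of $x$, if there is one.

**The rule $F$ at a cell $y$.**

1. A token ages.
2. A data particle whose owner has a target $v$ takes the corresponding symbol of $c(v)$, with timer $0$. It is deleted if $v=0$. If the owner has no target, the particle ages.
3. An anchor ages. Any other node is deleted if it has no parent. A surviving node with stamp $n<I$ performs one step of $\Gamma$, provided each of its neighbours in the lane exists, is unique and has stamp $n$ or $n+1$.
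4. Suppose $y$ is vacant and has room. If $y$ is a place of a cell with a non-zero target, the corresponding data particle is created. Otherwise a node $(x,\ell,i)$ with stamp and timer $0$ is created, provided that:
   - $y$ is an allowed position for it, outside $[x-B,x+B']$;
   - no node has its name or the name of one of its children;
   - its parent exists or, for $i=0$, the cell $x$ owns at least 60 calls.

A new anchor has request $s$ if all $G$ keys of $x$ are present and spell the key word of $s$. Otherwise its request is $0$. Choices in item 4 are made in a fixed translation-invariant order. All the conditions can be checked within distance $R$ of $y$.

**Lemma 3.3.** *There is an automaton $\Gamma$ satisfying $(\Gamma)$ at all large scales.*

*Proof.* Given $\Gamma$, $M$ and a window of radius $R$, the value of $F$ can be computed in time polynomial in $M$. The only non-trivial task is to find candidates. Sudan's algorithm [15] lists the polynomials of degree at most $d$ that fit more than $\sqrt{2dL}$ of $L$ given points. It can be run in deterministic time polynomial in $L$ and $q$, and $L/3>\sqrt{40M'L}$.

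From any Turing machine $\mathcal T$, one can effectively build a cellular automaton $\Gamma(\mathcal T)$ which unpacks the readings, runs $\mathcal T$ on $M'$ and the window they describe, tests for room and displays the result. By Kleene's recursion theorem, there is a machine $\mathcal T$ that computes the rule $F$ associated with $\Gamma(\mathcal T)$.

This machine only evaluates single steps of $\Gamma(\mathcal T)$, so it runs in polynomial time. Hence $\Gamma(\mathcal T)$ needs time and space polynomial in $M$, which is less than $I$ for large $M$. $\square$

## 4 From one scale to the next

**Theorem 4.1.** *Let $(\eta_t)$ be a reliable history of scale $M$ that starts from the encoding of $\xi$. There is a reliable history $(\eta'_t)$ of scale $M'$ that starts from $\xi$, with periods at least twice as long, such that the following holds for all $y$ and $t$.*

*With probability at least $1-2^{-M}$, on $[y-B',y+B']$ the configuration $\eta_t$ is the encoding of the restriction of $\eta'_t$ to $[y-2B',y+2B']$. If $t$ is in the first period of scale $M$, then on the same event $\eta_t=\eta_0$ on $[y-B',y+B']$.*

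The proof occupies this section. We refer to periods and blocks of scale $M'$ as *long periods* and *large blocks*.

### 4.1 Slots and clusters

An *epoch* consists of $\tau=4A$ periods, and a *box* is the product of a column and an epoch. Distances between boxes are measured in the sup norm on their indices. Put $\Delta=100m$.

A *slot* is a pair formed by a cell $x$ and an epoch. Its *seat* consists of two boxes of that epoch, in the column of $x$ and in the column to its left. Its *territory* consists of the fewer than 500 boxes within distance 10 of the seat.

In each long period, we reserve separate epochs for each residue class of cells modulo $\Delta W$:

- $\lceil 8mp^{-H}\rceil$ epochs for *move slots*;
- $m$ epochs for *spark slots* of type $s$, for each $s\in\Theta'$.

The reserved epochs are at distance at least $\Delta$ from each other and from the ends of the long period. Distinct seats are then at distance at least $\Delta-1$. Since $p^{-H}\le2^{256M^5}$, a long period can be made of at most $2^{M'/2}$ periods. A large block is a rectangle of at most $2^{3M'}$ boxes, with sides at least $\Delta$.

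The *triggers of a slot* of $x$ are those of the $H$ calls of $x$ in the second period of the epoch. For a spark slot of type $s$, we add those of the $G$ keys spelling $s$ in the first period.

Set $X'(x,s,n)=1$ if all the triggers of the $m$ spark slots of $x$ of type $s$ in long period $n$ are on. These slots are then *live*. The variables $X'$ are i.i.d. with parameter $p^{m(G+H)}$, which lies in $[2^{-M'^4},2^{-10M'}]$.

A trigger that is on is *stray* unless it belongs to a live slot. The *weight* $w(\beta)$ of a box $\beta$ is the sum of $Z$ over its blocks, plus its number of stray triggers.

**Lemma 4.2.** *With $\delta=2^{-2M}$, for every finite set $S$ of boxes,*
$$\mathbb E\Big[\prod_{\beta\in S}\varphi(w(\beta))\,\Big|\,X'\Big]\le\delta^{|S|}.\tag{2}$$

*Proof.* Given $X'$, any $k$ prescribed triggers are all stray with probability at most $p^k$. Indeed, the conditioning acts on disjoint groups of triggers, and in each group it says either that none is stray or that not all are on.

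Now use $\varphi(\sum n_i)\le\prod(1+\varphi(n_i))-1$, expand the product, and apply (1) conditionally on $X$. Each box contributes a factor of at most $(1+2^{-10M})^\tau(1+2p)^{\tau W|\Theta|}-1\le\delta$. $\square$

A box is *disturbed* if it contains a block with $Z>0$ or a trigger that is on. A box is *quiet* if no box of its epoch or the preceding one is disturbed, in its column or the two adjacent ones. Otherwise it is *busy*. A *run* is a maximal sequence of consecutive busy boxes in one column.

A *cluster* is a maximal set of disturbed boxes connected by steps of length at most 4. Each busy box is attached to one cluster, and adjacent busy boxes are attached to the same one.

The boxes of positive weight in a cluster are connected by steps of length at most 10. The number of sets of $n$ boxes that are connected in this sense and contain a given box grows only exponentially in $n$. So (2) shows that all clusters are almost surely finite.

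A cluster is *good* if its total weight $w$ is at most $m$, and *bad* otherwise. We will use three geometric facts.

- A good cluster has diameter at most $10m+20$. It meets at most one live seat, and if it meets one, it lies with its busy boxes in a single long period.
- A bad cluster meets at most $w/m$ live seats. Indeed, if it meets several, each has at least $m$ boxes of positive weight within distance $\Delta/3$.
- The busy boxes of a bad cluster meet at most $12w/m$ large blocks. To see this, cut a tour of a spanning tree of its boxes of positive weight into at most $3w/m$ pieces of at most $m$ steps. Each piece accounts for at most four large blocks.

### 4.2 The simulated history

A set of cells is *clean* if its cells own no token and no node, all of them are exact with timers $0$, and those with non-zero values are at least $B'$ apart.

**Lemma 4.3.** *Throughout a quiet box, the set of cells within $W/2$ of its column is clean, and the particles they own do not change.*

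*Proof.* Consider the cells within $9W/10$ of the column, starting from the beginning of the preceding epoch. Their particles lie in a region where only moves occur and every cell is visited in each period.

After $A$ periods these cells own no token. No anchor is created from then on, so after $A$ more periods they own no anchor. The nodes with $|i|=1$ then disappear within one period and are not created again, and so on outwards. After $I$ more periods there is no node, and no ballot can open.

From this time on, a cell without a candidate never acquires one. A stable candidate remains the candidate and remains stable. A cell that does not obtain a stable candidate within the next $A$ periods loses all its data. The remaining particles leave room for the missing data of the stable candidates, which are restored within one more period.

Each of these last steps costs a margin of at most $W/50$. The total time is less than $\tau$, and afterwards no particle of the remaining cells can be created or changed. In the first epoch, the conclusions of all the steps hold from the outset. $\square$

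We can now define $\eta'_t(x)$, according to the box that contains $(x,t)$.

- In a quiet box, it is the value of $x$.
- In a run attached to a good cluster, it is the value of $x$ at the last time when $x$ was exact.
- In a run attached to a bad cluster, it keeps its initial value until some time in the last box. It then takes the value that $x$ has at the end of the run. Such a change is declared a fault.

**Lemma 4.4.** *In a good cluster, every change of $\eta'$ is a move of $F'$ or a spark allowed by $X'$.*

*Proof.* The cluster contains at most $m$ faults, and each one affects at most two nodes. Choose a lane number $\ell$ such that no fault of the cluster creates, alters or removes a node with that lane number.

*Step 1: sessions.* Lane $\ell$ of a cell $x$ has at most one anchor at a time. We call the lifetime of such an anchor a *session* of $x$.

When a node is created, no node bears its name or the name of one of its children. A node whose parent exists is never deleted. By induction on $|i|$, the nodes connected to the anchor were all created during the session, and persist until it ends.

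If the lane votes, all of its $2I+1$ nodes exist, and the vote is obtained by $\Gamma$ from readings made during the session. None of these readings is $\bot$. Moreover:

> (Lock) Once a session of $x$ has read a cell $z\ne x$, no ballot is open at $z$ until the session ends.

This holds because the node that read $z$ lies within $4B'$ of $z$.

*Step 2: writes.* An *episode* of $x$ is a time interval $[t_0,t_1]$ such that $x$ ceases to be exact at $t_0$ and is next exact at $t_1$. A *write* at $x$ is a move that creates, alters or deletes a data particle of $x$ while a ballot is open at $x$.

Suppose that a write occurs at a time $t\in[t_0,t_1]$. The current session of $x$ read $x$ when it was exact, hence before $t_0$. So all the writes of the episode belong to this session, and have the same vote.

We claim that if this session read $z\ne x$, there is no write at $z$ between that reading and $t_1$. While the session lasts, this follows from (Lock). Suppose that a write at $z$ occurs after the session ends, hence after $t$, and no later than $t_1$. The session of $z$ that makes it has read $x$ when $x$ was exact, hence before $t_0$. It was therefore in progress at time $t$, and the write at $x$ contradicts (Lock).

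*Step 3: words.* Call a place of $x$ *wild* if a fault of the cluster creates, alters or removes the data particle of $x$ at that place. There are at most $m$ wild places.

Let $a=\eta'(x)$. Let $v$ be the vote of the writes made so far in the current episode, with $v=a$ if there is none. We prove the lemma and the following statement together, by induction over the finitely many changes:

> $(*)$ At every place that is not wild, the word of $x$ agrees with $c(a)$ or with $c(v)$.

Since $3m<L/3$, statement $(*)$ has three consequences. The candidate of $x$, if any, is $a$ or $v$. There is a candidate if both $a$ and $v$ are non-zero. An episode ends with value $a$ or $v$. In particular, $\eta'(x)$ changes only at the end of an episode containing a write.

Suppose that $v\ne a$. By Step 2, all the values of other cells read by the session are still current, up to the end of the episode. So is the value of $x$, since during the session it could only have changed to $v$. By $(\Gamma)$, either $v=F'(\eta')(x)$, or $v$ is the request of the anchor and $x$ has room in $\eta'$.

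In the second case, the $G$ keys of $x$ spelled $v$ when the anchor was created. At most $m$ of them came from faults or stray triggers. The others came from the unique live slot of the cluster, whose type must therefore be $v$. So the spark is allowed, and in both cases the change at the end of the episode is legal.

It remains to check that moves preserve $(*)$. Writes and moves towards a candidate preserve it. Data can also be deleted by ageing, when $x$ has no target. If $x$ has no candidate, then $a$ or $v$ is $0$, so a vacancy is permitted by $(*)$.

Finally, a candidate is never unstable. Suppose that two cells $x,z$ at distance less than $B'$ both have candidates. If $\eta'(x)=0$, then $x$ has a pending vote $v\neq0$, so its session found room. Thus $\eta'(z)=0$, and by Step 2 there has been no write at $z$ since it was read. By $(*)$, $z$ has no candidate, a contradiction. So $\eta'(x)\neq0$, and likewise $\eta'(z)\ne0$. This is impossible: non-zero values are $B'$ apart at the start of a run, and legal changes fill only cells that have room. $\square$

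Each move of $\eta'$ at $x$ requires a write at $x$ in its own episode. Hence $x$ makes at most $1+Lr2^{M'/2}\le r'$ moves in a long period, and $\eta'$ is a history of scale $M'$.

**Lemma 4.5.** *A bad cluster of weight $w$ produces at most $w/4$ faults of $\eta'$.*

*Proof.* Say that a fault *touches* the owners of the particles it removes and creates, and that a stray trigger touches the owner of its token. The cluster contains at most $2w$ touches.

Consider a run and a cell $z$ within $B'$ of its column. Call $z$ *active* in the run if, during the run, it is touched at least 60 times or has a live slot.

An inactive cell never owns 60 calls, so no move creates an anchor for it. Faults do not supply anchors to all its lanes, so no ballot opens there. If it starts the run with value $0$, it never has a candidate and ends with value $0$. If it starts with a non-zero value and no active cell is at distance less than $B'$, its candidate remains stable and it ends with the same value.

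So a cell whose value changes is either active, or starts with a non-zero value at distance less than $B'$ from an active cell. Each active cell thus accounts for at most three changes in the run. Each touch and each live slot counts for at most two runs. The number of faults is at most
$$3\Big(\frac{4w}{60}+\frac{2w}{m}\Big)\le \frac w4.\qquad\square$$

A slot is *successful* if all its triggers are on, and its territory contains no other trigger that is on and no block with $Z>0$.

**Lemma 4.6.** *In a successful move slot of $x$, the cell $x$ is visited in $\eta'$. In a successful live slot of $x$ of type $s$, either $x$ has no room in $\eta'$ at some time, or the spark $s$ occurs at $x$.*

*Proof.* By Lemma 4.3, the surroundings are clean when the slot begins. We may assume that $x$ is not idle in $\eta'$ in the first case, and that it has room in the second.

The places of a cell span less than $B'-B'/M$, and cells with non-zero values are $B'$ apart. Therefore every interval of length $2B'$ contains a stretch of length $B'/M$ with no data particle.

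It follows that more than 60 of the call positions of $x$ have room. So at least 60 calls appear in the second period. In the case of a live slot, all the keys have already appeared in the first period: they lie in $[x-GB,x-B]$, which is far from all data when $x$ has room.

The allowed positions for each node also contain a stretch of length $B'/M=M^{14}B$ with no data. It contains at most $H+G+15JD=O(M^{12})$ other particles, so some allowed position has room. Tokens and anchors live for at least $A/r-1>I^3+3$ periods.

Until a ballot opens, each period therefore sees a node created or, if all nodes exist, a step of a node with minimal stamp. There are fewer than $I^3$ such events in all. The lanes read the same values and their anchors carry the same request. So a ballot opens, with vote $F'(\eta')(x)$ in the first case and $s$ in the second.

If the vote is non-zero, nothing obstructs the places of $x$. The word of $x$ is therefore rewritten within one more period. $\square$

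### 4.3 Proof of Theorem 4.1

For a large block $b'$, let $Y(b')$ be its number of faults. Let $E(b')$ be the event that one of its cells has no successful move slot, or that one of its triggers $X'$ is on and none of the corresponding $m$ live slots is successful. By Lemma 4.6, we may take $Z'=Y+\mathbf 1_E$.

Fix a finite set $S$ of large blocks. All probabilities below are conditional on $X'$.

*Faults.* Suppose that $Y>0$ throughout $S$. Let $U$ be the set of boxes of positive weight in the bad clusters whose busy boxes meet $S$. Let $k$ be the number of these clusters and $w$ their total weight. Then $w\ge mk$, $w\ge m|S|/12$ and $\sum_S Y\le w/4$. Hence
$$\prod_{S}\varphi(Y)^2\le 2^{w/2}\le 2^{-m|S|/48}\,2^{-mk/4}\prod_{\beta\in U}\varphi(w(\beta)).$$

The set $U$ is a union of $k$ disjoint connected sets. Each contains one of the at most $2^{3M'+1}|S|$ boxes within distance 10 of $S$. The sum of $\delta^{|C|}$ over the connected sets $C$ containing a given box is at most 1. Summing (2) over $U$ gives
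$$\mathbb E\prod_S\varphi(Y)^2\le2^{-m|S|/48}\big(1+2^{-m/4}\big)^{2^{3M'+1}|S|}\le 2^{-40M'|S|}.\tag{3}$$

*Unsuccessful slots.* Call a move slot *ready* if its triggers are on and no other trigger of its territory is on. These events are independent of each other and of $X'$, and each has probability at least $p^H/2$. If $E(b')$ occurs, one of the following holds for some cell $x$ of $b'$.

1. Fewer than $m$ move slots of $x$ are ready.
2. Each of the first $m$ ready slots of $x$ has a block with $Z>0$ in its territory.
3. For some $s$ with trigger on, each of the $m$ live slots of $x$ of type $s$ has a box of positive weight in its territory.

For given $x$ and $s$, each event has probability at most $2^{-m}$. This follows from Chernoff's bound in case 1, from (1) in case 2, and from (2) in case 3.

Territories are disjoint, so these bounds multiply over distinct large blocks that fall under the same case. One of the cases applies to at least a third of $S$. Therefore
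$$\mathbb P\Big(\bigcap_S E\Big)\le\big(W'(|\Theta'|+2)\,2^{-m/3}\big)^{|S|}\le2^{-40M'|S|}.\tag{4}$$

*Conclusion.* We have $\varphi(Z')\le2\varphi(Y)+2\cdot\mathbf 1_E$. Expand the product over $S$ and apply the Cauchy–Schwarz inequality with (3) and (4). This gives
$$\mathbb E\prod_S\varphi(Z')\le(4\cdot2^{-20M'})^{|S|}\le2^{-10M'|S|}.$$
So $\eta'$ is reliable.

Finally, a box is disturbed with probability at most $\tau2^{-10M}+\tau W|\Theta|p\le2^{-2M}$. With probability at least $1-2^{-M}$, the box containing $(y,t)$ and its two horizontal neighbours are thus quiet. Lemma 4.3 gives the remaining assertions. $\square$

**Corollary 4.7.** *Let $(\eta_t)$ be a reliable history of scale $M$. Suppose that $\eta_0$ is obtained by $K$ successive encodings. Then for every $y$ and every $t$ in the first $2^{K-1}$ periods, $\eta_t=\eta_0$ on $[y-B',y+B']$ with probability at least $0.99$.*

*Proof.* Apply Theorem 4.1 at the scales $M_1=M$, $M_2=M'$, and so on up to $M_K$. The time $t$ lies in the first period of scale $M_K$. With probability at least $1-\sum_k2^{-M_k}$, all the events of the theorem occur. The configuration of scale $M_K$ is then unchanged near $y$. By descending induction, so are those of the lower scales. $\square$

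## 5 The twenty-state automaton

From now on the scale $M$ is fixed. We construct a PCA that realizes a reliable history of scale $M$.

### 5.1 Definition

Each cell carries a *bit* and one of ten *marks*:
$$\square,\quad \mathsf a,\quad\mathsf s,\quad\mathsf d,\quad\mathsf h_0,\mathsf h_1,\mathsf h_2,\mathsf h_3,\quad\mathsf p_0,\mathsf p_1 .$$
The bits form the *tape*. The mark $\square$ is the *blank*, the marks $\mathsf h_c$ are *heads*, with $c$ taken modulo 4, and the marks $\mathsf p_\rho$ are *pointers*.

The parameters are an integer $N$, chosen in Section 5.2, and two small numbers $\theta,\sigma$. At each step, each cell draws five independent events:

| Event | birth | pass | emit | decay | noise |
|---|---|---|---|---|---|
| Probability | $\sigma$ | $\theta$ | $\theta^{N-1/2}$ | $\theta^{N+1/2}$ | $\zeta=\theta^{N+1}$ |

The new mark is given by the first line of the following table that applies. The bit is unchanged, except where stated.

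| Own mark | Condition | New mark |
|---|---|---|
| $\mathsf s$ | left is $\square$ | $\mathsf p_1$ |
| $\mathsf p_\rho$ | right is $\mathsf h_0$ | $\mathsf d$ |
| | right is $\mathsf h_2$ | $\mathsf p_1$, and $\rho$ is added to the bit modulo 2 |
| | right is $\mathsf h_3$ | $\mathsf p_0$ or $\mathsf p_1$, by a fair coin |
| | right is a pointer or $\square$ | the mark on the right |
| | otherwise | $\mathsf p_\rho$ |
| $\mathsf h_c$ | $c=1$, left is $\mathsf p_\rho$ with bit $u$, right is neither $\mathsf a$ nor $\mathsf s$ | $\mathsf p_{\rho u}$ |
| | $c=3$, left is $\mathsf a$ or $\mathsf s$ | $\mathsf a$ |
| | otherwise | $\mathsf d$ |
| $\mathsf a$ or $\mathsf s$ | right is $\mathsf h_c$ | $\mathsf h_{c+1}$ |
| | right is $\square$, and emit | $\mathsf h_1$ |
| | left is $\mathsf s$ or a pointer, and pass | $\mathsf s$ |
| | otherwise | $\mathsf a$ |
| $\mathsf d$ | right is a head or $\square$ | the mark on the right |
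| | otherwise | $\mathsf d$ |
| $\square$ | left is $\mathsf s$ | $\mathsf a$ |
| | birth | $\mathsf s$ |
| | otherwise | $\square$ |

In case of decay, the new mark is then replaced by $\square$. In case of noise, the whole new state is instead drawn from a law that may depend arbitrarily on the neighbourhood.

Let $f_0$ be the transition function without noise. Our proof applies to every $f$ satisfying $f\ge(1-\zeta)f_0$ entrywise. The functions with $f>(1-\zeta)f_0$ entrywise have positive rates and form a non-empty open set.

### 5.2 Executing a program

Consider a machine that moves along the tape and has a one-bit register $\rho$, initially 1. It has four instructions.

| Digit | Name | Effect |
|---|---|---|
| 0 | left | move left |
| 1 | right | multiply $\rho$ by the current bit, then move right |
| 2 | flip | add $\rho$ to the current bit, then set $\rho=1$ |
| 3 | toss | set $\rho$ to a fair random bit |

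The base-4 digits of $N$, read from the least significant one, form a program. We assume that it never moves to the left of its starting cell.

A *free execution* is the evolution that starts from a single mark $\mathsf s$ among blanks, with no birth and no noise.

**Lemma 5.1.** *With probability tending to 1 as $\theta\to0$, a free execution is* correct: *it occupies only its starting cell and the next $N$, runs the program on the tape, and leaves all marks blank within $\theta^{-N}$ steps.*

*Proof.* After one step the marks read $\mathsf p_1\mathsf a$. Suppose the pointer is followed by $n$ marks $\mathsf a$ or $\mathsf s$. This string is extended when a signal $\mathsf s$ crosses it, which requires $n$ passes along a diagonal of space-time. Distinct diagonals succeed independently, with probability $\theta^n$.

The last mark emits a head with probability $\theta^{N-1/2}$ per step. With probability $1-O(\theta^{1/2})$, the first emission therefore occurs when $n=N$, and no further extension takes place.

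The head travels to the left and counts the marks $\mathsf a$ or $\mathsf s$ modulo 4, including the one that emitted it. It leaves behind an $\mathsf a$ for every fourth one, and $\mathsf d$ elsewhere. It reaches the pointer with index $N\bmod4$, and $\lfloor N/4\rfloor$ marks $\mathsf a$ remain.

The table then executes the corresponding instruction. The position of the machine is that of the rightmost pointer, and its register is the index of this pointer. The pointers to its left copy this index, so it is preserved by a move to the left.

The first digit is not 0. So from then on, between the arrivals of heads, the rightmost pointer is followed by $\mathsf d$, and no more signals are sent. The trailing marks $\mathsf d$ vanish, and the last $\mathsf a$ emits the next head, which delivers the next digit. After the last digit no $\mathsf a$ remains, and all marks are erased from right to left.

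This description is valid if emissions are at least $2N$ steps apart and no decay occurs in the $N+1$ cells. The total duration is $O(\theta^{-N+1/2})$ in probability, so both conditions hold with probability tending to 1. $\square$

**Lemma 5.2.** *Any map from $\{0,1\}^n$ to itself can be programmed on a window of $n$ cells. So can the operation which adds a fair coin to one bit if prescribed other bits have prescribed values.*

*Proof.* Start at a cell $y$ with $\rho=1$. The instruction flip negates the bit. The sequence (right, flip) adds bit $y$ to bit $y+1$. Hence (right, flip, left, right, flip) is a move to the right with no other effect. The sequence (right, left, left, flip) adds bit $y$ to bit $y-1$. We can therefore move freely, negate bits and exchange adjacent bits.

A series of instructions right, followed by flip, adds the product of consecutive bits to the next one. Conjugating by negations and exchanges, we obtain the transposition of any two words that differ in one bit. These transpositions generate all permutations of $\{0,1\}^n$.

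Next, cross the whole window with right, come back with left, and flip. This sends the all-ones word to another word and fixes all the others. Together with the permutations, this map generates all maps. For the random operation, put a toss before the series of instructions right. $\square$

We write particles on the tape using *frames*. These are the words of length $B$ of the form
$$110\,u_10\,u_20\cdots u_k0\,0,\qquad k=(B-4)/2.$$
A frame contains $11$ only at its start, and ends with $0$. So two occurrences of frames never overlap.

Assign a distinct frame to each label in $\Sigma$, and a further *auxiliary* frame to each string $u\in\{0,1\}^{M^2}$, with $u$ written in fixed positions. The tape *decodes* to the configuration having particle $s$ at $y$ exactly when the frame of $s$ starts at $y$.

Writing a frame at a cell $x$ that is occupied or has room changes the decoded configuration only at $x$. If an auxiliary frame starts at $x$, then $x$ has room.

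Assign a distinct string of $\{0,1\}^{M^2}$ to each $s\in\Theta$, and call the other strings *ordinary*. By Lemma 5.2, there is a program on the window $[x-R,x+R+B)$, starting at $x-R$, which does the following.

1. If $x$ has room, write the auxiliary frame of the zero string at $x$.
2. Toss $M^2$ coins. If an auxiliary frame starts at $x$, add them to its string.
3. If the auxiliary frame of the string of some $s\in\Theta$ starts at $x$, write the frame of $s$. Otherwise apply $F$ at $x$, writing an auxiliary frame for a deletion.

Append an instruction right, so that the last digit is non-zero. This defines $N$. The program performs the spark $s$ if its coins form the string of $s$ and $x$ has room. In all other cases it visits $x$.

### 5.3 A reliable history

We take $\theta=2^{-8j}$ with $j$ large. In this subsection, constants may depend on $M$ and $N$ but not on $\theta$. A period has $T=\theta^{-N-7/8}$ steps, and is divided into *rounds* of $\theta^{-N-3/4}$ steps.

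Let each string of $\{0,1\}^{M^2}$ *fire* at each point of space-time, independently, with probability $\sigma_0=M^22^{-M^2}/T$. A birth is the event that some string fires. This defines $\sigma$. A firing at cell $x-R$ is *aimed at* $x$.

When a cell needs a coin, it takes the next unused bit of the string of the latest firing at most $N$ cells to its left. If several strings fired at that point, one of them is chosen uniformly, once and for all. Other ties are resolved in a fixed order, and a fresh coin is used if no bit is available. By symmetry among the strings, the coins are fair and independent, so this is a construction of our PCA.

Set $X(x,s,n)=1$ if the string of $s$ fires at $x-R$ during period $n$. These triggers are i.i.d. Their parameter is between $M^22^{-M^2}/2$ and $M^22^{-M^2}$, as required by Definition 3.2.

**Proposition 5.3.** *For small $\theta$, the PCA started with blank marks defines a reliable history $(\eta_t)$ with triggers $X$, starting from the decoded initial tape. For all $y$ and $t$, the decoded tape at time $t$ agrees with $\eta_t$ on $[y,y+B)$ with probability at least $0.99$.*

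*Proof.* *Step 1: incidents.* An *incident* is any of the following:

- a noise event;
- $N+1$ consecutive passes along a diagonal;
- a pass at a cell, at the same step as a decay at its left neighbour;
- a cell with no decay during a round;
- two firings within $100N$ cells and ten rounds of each other;
- a firing whose free execution is not correct, or does not end within its round.

The probability of an incident at a given cell in a given period tends to 0 with $\theta$. For the first three kinds it is $O(\theta^{1/8})$, $O(\theta^{1/8})$ and $O(\theta^{5/8})$. For the fourth it is at most $\theta^{-1/8}\exp(-\theta^{-1/4})$, and for the fifth it is $O(\theta^{1/8})$. For the last kind, use Lemma 5.1.

*Step 2: erasure.* Suppose that an interval has no firing and no incident for three rounds. We claim that, except within $2N$ of its ends, it is then blank, and remains so until the next firing or incident. This holds whatever its initial marks and whatever happens outside.

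Call a pointer followed by $\mathsf a$ or $\mathsf s$ a *source*. After the first step, a mark $\mathsf s$ cannot have a blank on its left, since this would need a pass next to a decay. Inspection of the table then shows that no new source appears. The existing sources decay by the end of the second round.

Every $\mathsf s$ traces back to a source along a diagonal of at most $N$ passes. To have all of them gone in time, note that only a source created at the very first step can outlive the first round. Allowing one more round for it, and $N+1$ steps for the last signals, no $\mathsf s$ remains. A blank cell can then no longer change, and the decays of one further full round erase everything. This proves the claim with four rounds in place of three, which is the form we use.

Call a firing *safe* if there is no incident within $100N$ of it, in its round or the ten preceding ones. By the claim, a safe firing occurs in blank surroundings, and produces exactly its free execution.

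Suppose there is no incident within $200N$ of $y$ in the current round or the twenty preceding ones. Then either there has been no firing within $10N$ of $y$ in the current round or the four preceding ones, and $y$ is blank; or there has been one, which is safe and is the only one nearby. In both cases, any mark at $y$ belongs to the execution of a safe firing.

*Step 3: the history.* At the end of the execution of each safe firing, we first adjust $\eta$ on its window to agree with the decoded tape as it was when the execution began. We then perform the spark or visit of the program. At the end of each period, we adjust $\eta$ everywhere to the decoded tape. Adjustments are declared faults, as are the moves of a cell beyond the first $r$ in a period.

Call a block *troubled* if there is an incident within $300N$ of it, in its period or the preceding one. By Step 2, no adjustment changes an untroubled block, and all firings aimed at it are safe.

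Let $Y_x$ be the number of firings aimed at $x$ in the period under consideration. For an untroubled block $b$, we can take $Z(b)$ equal to
$$Z_0(b)=\mathbf 1\{\text{some cell of } b\text{ has no ordinary firing aimed at it}\}+\sum_{x\in b}(Y_x-r)^+ .$$
For a troubled block, we can take $Z(b)=Z_1(b)=2W(1+\sum_xY_x)$, where the sum is over its column and the two adjacent ones.

*Step 4: the estimate.* Condition on $X$. The firings remain independent for distinct pairs of a cell and a period. Each $Y_x$ is stochastically dominated by $|\Theta|$ plus a binomial variable of mean $M^2$. The ordinary firings are unaffected by the conditioning, so a cell receives none with probability at most $e^{-M^2/2}$.

Since $r=2^M$, it follows that $\mathbb E[\varphi(Z_0(b))^3\mid X]\le2^{-33M}$. The variables $Z_0(b)$ are conditionally independent. There is also a constant $C$ such that, for every finite set $S$ of blocks,
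$$\mathbb E\Big[\prod_{b\in S}8^{Z_1(b)}\,\Big|\,X\Big]\le C^{3|S|}.$$

The event that a block is troubled depends on a bounded number of cells and periods. Conditioning on $X$ multiplies its probability by at most a constant, and these events are finitely dependent. So all the blocks of $S$ are troubled with conditional probability at most $\varepsilon^{3|S|}$, where $\varepsilon\to0$ as $\theta\to0$.

Sum over the subset of $S$ that is troubled, and apply Hölder's inequality with three factors. We obtain
$$\mathbb E\Big[\prod_{b\in S}\varphi(Z(b))\,\Big|\,X\Big]\le(C\varepsilon+2^{-11M})^{|S|}.$$
For small $\theta$, this proves (1).

Finally, the decoded tape can differ from $\eta_t$ on $[y,y+B)$ only if a nearby block is troubled or a nearby execution is in progress. Both events have probability tending to 0 with $\theta$. $\square$

### 5.4 Proof of Theorem 2.2

Fix $\theta$ as in Proposition 5.3, and any transition function $f>(1-\zeta)f_0$. Let $U$ be the event that the decoded tape has a particle in $[0,B)$. It depends on finitely many cells.

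Start first from the all-zero tape with blank marks. The empty configuration is its own encoding at every scale. By Corollary 4.7 and Proposition 5.3, $U$ has probability at most $0.02$ at all times. Any limit point $\nu_0$ of the time averages is invariant and shift-invariant, and satisfies $\nu_0(U)\le0.02$.

Now fix $K$. At scale $M_{K+1}$, put a particle at every multiple of $M_{K+1}^3$, and encode this configuration $K$ times. The result is periodic, and its particles occupy a fraction
$$\prod_{k\le K}(1-1/M_k)\ge0.99$$
of the multiples of $B$. Write it on the tape, with zeros between the frames and with blank marks.

Average the law of the PCA over all shifts of this configuration and over the first $2^{K-1}$ periods. We obtain a shift-invariant measure $\mu_K$. By Corollary 4.7 and Proposition 5.3, $\mu_K(U)\ge0.97$. Any limit point $\nu_1$ of $(\mu_K)$ is invariant and shift-invariant, and satisfies $\nu_1(U)\ge0.97$. Hence $\nu_0\ne\nu_1$. $\square$
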